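\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}

\title[Local boundary regularity for the 2-Hessian equation]{Local boundary regularity for the oblique derivative problem of the 2-Hessian equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a purely local Hessian estimate up to the boundary for the equation $\sigma_2(D^2u)=f>0$ with an oblique derivative condition. It holds in all dimensions, for every smooth oblique field, on any boundary portion of nonnegative mean curvature. It depends on the solution only through its supremum norm, and it fails wherever the mean curvature is negative. As consequences we obtain local boundary regularity of Lipschitz viscosity solutions, classical solvability on weakly mean convex domains, and a Liouville theorem in the half space.
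\end{abstract}

\maketitle

\section{Introduction}

The 2-Hessian equation
\begin{equation}\label{eq}
\sigma_2(D^2u)=\sum_{i<j}\lambda_i(D^2u)\lambda_j(D^2u)=f(x)>0
\end{equation}
is the Monge--Amp\`ere equation when $n=2$. When $n=3$ and $f=1$, it is the special Lagrangian equation of critical phase. It is elliptic on \emph{admissible} functions, whose Hessians lie in the cone $\Gamma_2=\{W:\tr W>0,\ \sigma_2(W)>0\}$. Its Dirichlet problem on strictly mean convex domains was solved by Caffarelli--Nirenberg--Spruck \cite{CNS}.

For the $k$-Hessian equation with $k\ge3$, the examples of Pogorelov and Urbas \cite{U90} rule out interior Hessian estimates. For \eqref{eq}, such estimates were proved by Heinz \cite{Heinz} for $n=2$, by Warren--Yuan \cite{WY} and Qiu \cite{Qiu} for $n=3$, and by Shankar--Yuan \cite{SY} for $n=4$. Li--Wu \cite{LW} recently proved them in all dimensions, and Chen--Zhou--Zhu \cite{CZZ} allowed H\"older right hand sides.

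In this paper we ask whether this local theory extends to the boundary, for the problem
\begin{equation}\label{P}
\left\{
\begin{aligned}
\sigma_2(D^2u)&=f(x)&&\text{in }\Omega\cap B_1,\\
\beta(x)\cdot Du&=\varphi(x,u)&&\text{on }\partial\Omega\cap B_1.
\end{aligned}
\right.
\end{equation}
Here $\beta\cdot\nu>0$, where $\nu$ is the inner unit normal. Nothing is prescribed on $\Omega\cap\partial B_1$.

The classical second derivative estimates for such problems are global, and they require uniform convexity of the whole domain. The Neumann problem, $\beta=\nu$, was solved by Lions--Trudinger--Urbas \cite{LTU} for the Monge--Amp\`ere equation. For $k$-Hessian equations it was solved by Trudinger \cite{Tr} in balls and by Ma--Qiu \cite{MQ} in uniformly convex domains. Urbas \cite{U95} treated oblique conditions in dimension two. Jiang--Trudinger \cite[Section 4.4]{JT1} expected the Neumann estimates to persist in uniformly $(k-1)$-convex domains, and this is listed as open by Chen--Zhang \cite{CZ}. Solvability under oblique conditions is listed as open by Wang \cite{PW}.

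Local boundary estimates are known for equations with a favorable lower order term. They were proved by Jiang--Trudinger \cite{JT3} for strictly regular augmented Hessian equations, and by Chen--Wei \cite{CWei} for the $\sigma_2$-curvature equation of conformal geometry. Equation \eqref{eq} has no such term.

Let $H$ be the mean curvature of $\partial\Omega$, with the sign that is positive for a ball. Our main result is the following.

\begin{theorem}\label{thm1}
Let $n\ge2$, and let $\Omega\subset\R^n$ be a smooth domain with $0\in\partial\Omega$ and $H\ge0$ on $\partial\Omega\cap B_1$. Let $f,\beta,\varphi$ be smooth, with $\inf f>0$ and $\inf\beta\cdot\nu>0$. Then every bounded admissible solution $u\in C^\infty(\overline\Omega\cap B_1)$ of \eqref{P} satisfies
\[
\sup_{\Omega\cap B_{1/2}}\big(|Du|+|D^2u|\big)\le C.
\]
The constant depends only on $n$, $\Omega$, $\sup|u|$, $\inf f$, $\inf\beta\cdot\nu$, $\|f\|_{C^2}$, $\|\beta\|_{C^3}$, and the $C^3$ norm of $\varphi(x,z)$ on $\{|z|\le\sup|u|\}$.
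\end{theorem}

The field $\beta$ need not be close to $\nu$, and $\varphi$ need not be monotone in $z$. To our knowledge the theorem is new for every $n\ge3$, even for nonconstant Neumann data on a hyperplane.

\begin{remark}\label{sharp}
The condition $H\ge0$ is necessary. Suppose $H(0)<0$, and let $d$ be the distance to $\partial\Omega$, so that $\Delta d>0$ near $0$. The functions $u_\ve=(d+\ve)^{3/2}$ satisfy
\[
\sigma_2(D^2u_\ve)=\tfrac98\Delta d+\tfrac94(d+\ve)\,\sigma_2(D^2d),\qquad
\beta\cdot Du_\ve|_{\partial\Omega}=\tfrac32\sqrt\ve\,\beta\cdot\nu .
\]
In a fixed small ball they are admissible, their data are uniformly smooth, and the right hand sides are uniformly positive. However, $D^2u_\ve(\nu,\nu)=\frac34\ve^{-1/2}$ on $\partial\Omega$. The limit $d^{3/2}$ solves a problem with smooth data and is not $C^{1,1}$. Li--Nguyen \cite{LN} found a similar behavior in conformal geometry.
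\end{remark}

We give three applications. The definition of viscosity solution is recalled in Section \ref{sec5}.

\begin{theorem}\label{thm2}
Let $\Omega,f,\beta$ be as in Theorem \ref{thm1}, and let $\varphi=\varphi(x)$ be smooth. Then every Lipschitz viscosity solution of \eqref{P} belongs to $C^\infty(\overline\Omega\cap B_1)$.
\end{theorem}

\begin{theorem}\label{thm3}
Let $\Omega$ be a bounded smooth domain with $H\ge0$. Let $f,\beta,\varphi$ be smooth, with $f>0$ on $\overline\Omega$, $\beta\cdot\nu>0$ on $\partial\Omega$, and $\varphi_z\ge\gamma>0$. Then there is a unique admissible $u\in C^\infty(\overline\Omega)$ with
\begin{equation}\label{GP}
\sigma_2(D^2u)=f\quad\text{in }\Omega,\qquad \beta\cdot Du=\varphi(x,u)\quad\text{on }\partial\Omega .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm4}
Let $u\in C^\infty(\overline{\R^n_+})$ satisfy $\sigma_2(D^2u)=1$ and $|u|\le C(1+|x|^2)$. Suppose that $\beta\cdot Du$ is affine on $\{x_n=0\}$ for some constant vector $\beta$ with $\beta_n>0$. Then $u$ is a quadratic polynomial.
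\end{theorem}

\begin{remark}
Theorem \ref{thm3} contains the case $k=2$ of the two open problems quoted above. In the plane, Jian--Tu \cite{JTu} proved Theorem \ref{thm4} for $\beta=\nu$ without a growth condition. For $n\ge3$ some growth condition is needed, because Warren's solution \cite{Wa} $(x_1^2+x_2^2-1)e^{x_3}+\frac14e^{-x_3}$ has zero Neumann data on $\{x_1=0\}$.
\end{remark}

The proof of Theorem \ref{thm1} has three steps, all built on the function $w=\beta\cdot Du-\varphi(x,u)$.

First, we show that $|w|\le Cd^{2/3}$, without any information on the Hessian. The barrier is a convex function of $w$. This device comes from Qiu--Zhang \cite{QZ}, who used the square of $u_\nu-\varphi$ to bound $u_{\nu\nu}$ directly for special Lagrangian type equations on strictly convex domains, including \eqref{eq} for $n=3$.

The second step is the main one. We prove that $|D^2u|\le Cd^{-p}$, whereas rescaling the interior estimate gives no polynomial rate. We use a Pogorelov estimate whose cutoff compares $u$ with its own translates, mostly in the direction $\beta$. Such a cutoff has bounded gradient, and the decay of $w$ keeps its support away from $\partial\Omega$. Pogorelov estimates with a second solution as the cutoff appear in \cite{LW}, and a two-point version appears in Qiu--Yan \cite{QY}.

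Third, we construct from $w^2$ a strict subsolution of the linearized equation that vanishes to first order on $\partial\Omega$. It yields a maximum principle in thin boundary strips, which turns the polynomial bound into a uniform one.

\medskip
\noindent{\bf Notations.} We write $U_r=\Omega\cap B_r$. The letters $C,c$ denote positive constants depending only on the quantities in Theorem \ref{thm1}; we call such constants uniform. For a vector $\xi$ we put $u_{\xi\xi}=u_{ij}\xi^i\xi^j$. Repeated indices are summed.

\section{Preliminaries}

\subsection{Inequalities in the cone $\Gamma_2$}
We write $F[\xi]=F^{ij}\xi_i\xi_j$, and $|W|$ for the Hilbert--Schmidt norm.

\begin{lemma}\label{alg}
Let $W\in\Gamma_2$, $S=\tr W$ and $F=SI-W$. For every unit vector $e$,
\begin{equation}\label{id}
2SF[e]=2\sigma_2(W)+|W-S\,e\otimes e|^2 .
\end{equation}
Moreover:
\begin{enumerate}
\item $|W|\le S$, $\ \sigma_2(W)S^{-1}I\le F\le2SI$, and $\tr(FW')\ge0$ for all $W'\in\Gamma_2$;
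\item $\tr(FW^2)\le10S^2F[e]$;
\item if $\xi\cdot e=1$, then $S\le2W(\xi,\xi)+2|\xi|^4F[e]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identity \eqref{id} follows by expanding the square and using $S^2=|W|^2+2\sigma_2(W)$. These two identities give the first assertions of (1). The last one follows from $\tr(WW')\le|W||W'|\le S\tr W'$.

Put $Y=W-S\,e\otimes e$, so that $|Y|^2\le2SF[e]$. Then $\tr(FW^2)\le2S^2F[e]+4S|Y|^2$, which gives (2). Finally,
\[
W(\xi,\xi)\ge S-|\xi|^2\sqrt{2SF[e]}\ge\tfrac12S-|\xi|^4F[e].\qedhere
\]
\end{proof}

\subsection{Differentiating the equation}
For an admissible solution of \eqref{eq} we set
\[
S=\Delta u,\qquad F=SI-D^2u,\qquad L=F^{ij}\partial_{ij},\qquad E=F^{ij}u_{ik}u_{jk}.
\]
Then $\tr F=(n-1)S$ and $S\ge\sqrt{2f}\ge c$. The equation and the concavity of $\sigma_2^{1/2}$ give, for constant $\xi$,
\begin{equation}\label{diff}
Lu=2f,\qquad Lu_k=f_k,\qquad Lu_{\xi\xi}\ge f_{\xi\xi}-\frac{f_\xi^2}{2f}\ge-C|\xi|^2 .
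\end{equation}
The next lemma is a form of the almost Jacobi inequality of Shankar--Yuan \cite{SY}.

\begin{lemma}\label{jacobi}
Let $b=\log S$. At a point where $D^2u$ is diagonal, with entries $\lambda_k$, put $J=\{k:\lambda_k<-S/4\}$. Then
\[
Lb\ge\frac14\sum_{k\notin J}F^{kk}b_k^2-2\sum_{k\in J}F^{kk}b_k^2-CS .
\]
\end{lemma}

\begin{proof}
Put $t_k=\lambda_k/S$, so that $\sum t_k^2\le1$ and $F^{kk}=S(1-t_k)$. Differentiating $S^2-|D^2u|^2=2f$ gives
\[
S_k-\frac{f_k}S=\sum_it_iu_{iik},\qquad LS=|D^3u|^2-|DS|^2+\Delta f .
\]
We have $|D^3u|^2\ge\sum_kT_k$, where $T_k=u_{kkk}^2+3\sum_{i\ne k}u_{iik}^2$. By the Cauchy--Schwarz inequality,
\[
\Big(S_k-\frac{f_k}S\Big)^2\le\Big(t_k^2+\frac13\sum_{i\ne k}t_i^2\Big)T_k\le\frac{1+2t_k^2}{3}\,T_k .
\]
Therefore
\[
Lb\ge\sum_k\theta(t_k)F^{kk}b_k^2-C|Db|-C,\qquad\theta(t)=\frac{2(1+t)}{1+2t^2}-1 .
\]
Here $\theta\ge-1$ on $[-1,1]$ and $\theta\ge\frac13$ on $[-\frac14,1]$. Since $F^{kk}\ge f/S$, we also have $C|Db|\le\frac1{12}F[Db]+CS$. The lemma follows.
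\end{proof}

\subsection{The distance function}
Near $0$ the function $d$ is smooth up to the boundary, and we extend the normal by $\nu=Dd$. We divide the boundary condition by $\beta\cdot\nu$, and extend $\beta$ and $\varphi(\cdot,z)$ so that they are constant along normals. Thus, near $0$,
\[
\beta\cdot\nu=1,\qquad\text{and}\qquad w:=\beta\cdot Du-\varphi(x,u)\ \text{ vanishes on }\partial\Omega .
\]
Let $\kappa_i$ be the principal curvatures at the nearest boundary point. By \cite[Section 14.6]{GT}, $\Delta d=-\sum\kappa_i/(1-\kappa_id)\le-\sum\kappa_i\le0$. Since $D^2d\,\nu=0$, identity \eqref{id} gives
\begin{equation}\label{Ld}
Ld=S\Delta d-\tr\big((D^2u-S\nu\otimes\nu)D^2d\big)\le C\sqrt{SF[\nu]} .
\end{equation}
This is the only use of $H\ge0$ in the proof of Theorem \ref{thm1}.

\subsection{Two known estimates}
The following interior estimate is \cite[Theorem 1.1 and Remark 1.4]{LW}. For variable $f$ see also \cite{CZZ}.

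\begin{theorem}\label{interior}
A smooth admissible solution of \eqref{eq} in $B_2$ satisfies
\[
\|u\|_{C^2(B_{1/2})}\le C\big(n,\|u\|_{L^\infty(B_2)},\|f\|_{C^{0,1}(B_2)},\inf f\big).
\]
\end{theorem}

In Section \ref{sec5} we also use the boundary estimate of Lieberman--Trudinger \cite{LT}, in the local form of Li--Zhang \cite{LZ}.

\begin{theorem}\label{EK}
Let $G$ be concave and uniformly elliptic. Suppose that $G(D^2u)=h_1$ in $\Omega\cap B_1$ and $\beta\cdot Du=h_2$ on $\partial\Omega\cap B_1$, where $\partial\Omega$ and $\beta$ are smooth and $\inf\beta\cdot\nu>0$. Then, for some $\alpha>0$, the norm $\|u\|_{C^{2,\alpha}(\Omega\cap B_{1/2})}$ is bounded in terms of $n$, $\Omega$, $\beta$, the ellipticity constants, $|G(0)|$, $\|u\|_{L^\infty}$, $\|h_1\|_{C^{0,1}}$ and $\|h_2\|_{C^{1,1}}$.
\end{theorem}

\section{$C^0$ and $C^1$ estimates}

\subsection{The $C^0$ estimate}
This estimate is needed only for Theorem \ref{thm3}.

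\begin{lemma}\label{C0}
Under the assumptions of Theorem \ref{thm3}, admissible solutions of \eqref{GP} are bounded in terms of $n$, $\Omega$, $\gamma$, $\sup f$, $\sup|\beta|$ and $\sup|\varphi(\cdot,0)|$.
\end{lemma}

\begin{proof}
The subharmonic function $u$ attains its maximum at a boundary point, where $\varphi(x,u)=\beta\cdot Du\le0$. Choose $A$ with $\sigma_2(2AI)>\sup f$. Then $u-A|x|^2$ attains its minimum at a boundary point, where $\varphi(x,u)\ge2A\,\beta\cdot x$. Both bounds now follow from $\varphi_z\ge\gamma$.
\end{proof}

\subsection{The local gradient estimate}
For related gradient estimates see \cite{JT1,PW}. We include a proof of the local statement that we need.

\begin{theorem}\label{grad}
Under the assumptions of Theorem \ref{thm1}, there are uniform constants $r,C$ such that $|Du|\le C$ in $U_{r/2}$.
\end{theorem}

\begin{proof}
Set
\[
Q(x,z,p)=|p-(p\cdot\nu)\nu|^2+(\beta\cdot p-\varphi(x,z))^2,\qquad q=Q(x,u,Du).
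\]
Then $Q_{pp}\ge cI$. Where $|Du|$ exceeds a uniform constant, $q$ and $Q_p\cdot Du$ are comparable to $|Du|^2$, and $|Q_p|\le C|Du|$. Let
\[
\zeta=r^2-|x|^2+A_0rd,\qquad A_0=2\sup|\beta|+1 .
\]
The set $X=\overline\Omega\cap\{\zeta\ge0\}$ lies in $\overline B_{(A_0+1)r}$. We have $\zeta\ge3r^2/4$ in $U_{r/2}$, and $D_\beta\zeta\ge r\ge\zeta/r$ on $X\cap\partial\Omega$. Put $m=\max_X\zeta|Du|$ and consider
\[
\Phi=\zeta^2q+\Lambda(e^u+A_1d),\qquad\Lambda=A_2(1+m).
\]
Suppose that $\Phi$ attains its maximum over $X$ at a point where $\zeta>0$ and $|Du|$ is large.

{\bf Case 1:} the point lies on $\partial\Omega$. Differentiating $w=0$ tangentially shows that the tangential part of $D^2u\,\beta$ is $O(|Du|)$. Hence $|D_\beta q|\le C|Du|^2\le Cq$, and
\[
0\ge D_\beta\Phi\ge(2/r-C)\zeta^2q+\Lambda(e^u\varphi+A_1).
\]
We fix $r$ small and $A_1$ large so that this is impossible.

{\bf Case 2:} the point lies in $\Omega$. From $D\Phi=0$ we get
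\[
\zeta^2D^2u\,Q_p=-\Lambda e^uDu+O(m|Du|+\Lambda).
\]
If $A_2$ and $|Du|$ are large, then $D^2u(Q_p,Q_p)<0$. Lemma \ref{alg}(3) with $e=Du/|Du|$ now gives $F[Du]\ge cS|Du|^2$.

By \eqref{diff} and the Cauchy--Schwarz inequality,
\[
Lq\ge cE-CS|Du|^3,\qquad F[Dq]\le C|Du|^2E+CS|Du|^4 .
\]
It follows that $L(\zeta^2q)\ge-C(1+m)S|Du|^2$. Consequently
\[
0\ge L\Phi\ge-C(1+m)S|Du|^2+\Lambda S(c|Du|^2-C),
\]
which is false when $A_2$ and $|Du|$ are large.

So $\zeta=0$ or $|Du|\le C$ at the maximum point. Thus $cm^2-C\le\max\Phi\le C(1+m)$, and $m\le C$.
\end{proof}

\section{Second order estimates}

Fix a small uniform $R$ and a uniform $K\ge1$ such that $d$ is smooth, \eqref{Ld} holds and $|Du|\le K$ in $U_{8R}$. By \eqref{diff},
\begin{equation}\label{Lw}
|Lw|\le C(S+\sqrt{SE}),\qquad L|Du|^2\ge2E-C,\qquad D_\beta w=u_{\beta\beta}+O(1).
\end{equation}
The first bound holds as well for any function $a^k(x,u)u_k+a(x,u)$ whose coefficients are bounded in $C^2$. By Lemma \ref{alg}(3),
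\begin{equation}\label{dich}
S\le2u_{\beta\beta}+CF[\nu].
\end{equation}
For $0<r\le r_0$, where $r_0\le R/4$ is a small uniform constant, we write
\[
M(x_0,r)=\sup_{\Omega\cap B_r(x_0)}S,\qquad V(x_0,r)=\{x\in\Omega\cap B_r(x_0):d(x)<r^6\}.
\]

\subsection{The boundary operator and the double oblique derivative}
Let $A_0=1+R^{-2}\sup_{U_{8R}}|w|$. For $x_0\in\partial\Omega\cap B_{6R}$ and $\ve\ge0$, consider
\[
Z=\pm w-\ve(K^2-|Du|^2)-A_0|x-x_0|^2 .
\]

\begin{lemma}\label{barrier}
There are uniform constants $\ve_0,a,C_1$ with the following property. Let $V\subset U_{8R}$ be open, $0\le\ve\le\ve_0$, and $\mu=\min\{1/\ve,\sup_VS\}$. If $B\ge C_1(1+\sqrt\mu)$, then $e^{aZ}-Bd$ has no local maximum in $V$.
\end{lemma}

\begin{proof}
At a local maximum we have $DZ=b\nu$ with $b=Be^{-aZ}/a$, and
\[
LZ+ab^2F[\nu]-b\,Ld\le0 .
\]
Since $Z\le\sup|w|$, once $a$ is fixed we can make $b/(1+\sqrt\mu)$ as large as we wish by the choice of $C_1$. In particular we may assume $b\ge1$. By \eqref{Ld}, $b\,Ld\le b^2F[\nu]+CS$. So \eqref{Lw} gives
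\begin{equation}\label{bar1}
(a-1)b^2F[\nu]\le C(S+\sqrt{SE})-2\ve E ,
\end{equation}
with $C$ independent of $a$.

The identity $D_\beta Z=b$ yields $|u_{\beta\beta}|\le b+C+C\ve S$. For small $\ve_0$, \eqref{dich} then gives $S\le C(b+F[\nu])$. There are two cases.

{\bf Case 1:} $S\le Cb$. By Lemma \ref{alg}, $SF[\nu]\ge f$ and $E\le10S^2F[\nu]$. Hence
\[
S+\sqrt{SE}\le CS^2F[\nu]\le Cb^2F[\nu].
\]
This contradicts \eqref{bar1} for a large uniform $a$, which we now fix.

{\bf Case 2:} $S\le CF[\nu]$. We have $\sqrt{SE}\le CS^2$, and also $C\sqrt{SE}-2\ve E\le CS/\ve$ if $\ve>0$. So the right side of \eqref{bar1} is at most $C(1+\mu)F[\nu]$. This is a contradiction for large $C_1$.
\end{proof}

\begin{theorem}\label{oblique}
We have
\begin{equation}\label{decay}
|w|\le Cd^{2/3}\quad\text{in }U_{3R}.
\end{equation}
Moreover, for $x_0\in\partial\Omega\cap B_{3R/2}$ and $r\le r_0$,
\begin{equation}\label{bb}
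|u_{\beta\beta}(x_0)|\le C\big(\sqrt{M(x_0,r)}+r^{-6}\big).
\end{equation}
\end{theorem}

\begin{proof}
Let $x\in U_{3R}$. We may assume $d(x)<R$. Take $x_0$ to be the nearest boundary point, and $V=\Omega\cap B_R(x_0)$. Then $Z\le0$ on $\partial V$. For $0<\ve\le\ve_0$, Lemma \ref{barrier} gives
\[
aZ\le e^{aZ}-1\le C_1(1+\ve^{-1/2})d\quad\text{in }V.
\]
Thus $|w(x)|\le C(\ve+\ve^{-1/2}d(x))$. The choice $\ve=\ve_0d(x)^{2/3}$ proves \eqref{decay}.

For \eqref{bb}, take $\ve=0$, $V=V(x_0,r)$ and $B=C(\sqrt{M(x_0,r)}+r^{-6})$ with $C$ large. On $\partial V\cap\partial\Omega$ we have $Z\le0$. On $\partial V\cap\partial B_r(x_0)$, \eqref{decay} gives $Z\le Cr^4-r^2\le0$. On $\{d=r^6\}$ we have $e^{aZ}\le Bd$. By Lemma \ref{barrier}, $e^{aZ}-1\le Bd$ in $\overline V$, with equality at $x_0$. Differentiating along $\beta$ at $x_0$ gives \eqref{bb}.
\end{proof}

\subsection{Polynomial growth of the Hessian}
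We begin with a pointwise version of the Pogorelov estimate of Chou--Wang \cite{CW}. As Mooney \cite{Mo} observed, the cutoff only has to satisfy an inequality for the linearized operator.

\begin{lemma}\label{pog}
Given $K_0$, there are positive constants $N\ge8$, $\alpha$, $\Lambda$, $C$, depending only on $K_0$ and uniform quantities, with the following property. Let $\eta$ be $C^2$ near a point of $U_{8R}$ at which
\[
0<\eta\le1,\qquad|D\eta|\le K_0,\qquad L\eta\ge-K_0 .
\]
If $\log S+N\log\eta+\alpha|Du|^2+\Lambda|x|^2$ has a local maximum at this point, then $\eta S\le C$ there.
\end{lemma}

\begin{proof}
We use the notation of Lemma \ref{jacobi} and take $\alpha=1/(32K^2)$. At the maximum point,
\[
b_k+N\frac{\eta_k}\eta+y_k=0,\qquad\text{where }y_k=2\alpha u_k\lambda_k+2\Lambda x_k,\quad y_k^2\le\frac\alpha4\lambda_k^2+8\Lambda^2 .
\]
Fix $\Lambda$ large enough to absorb the errors $CS$ in Lemma \ref{jacobi} and in \eqref{Lw}. Then
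\[
0\ge\frac14\sum_{k\notin J}F^{kk}b_k^2-2\sum_{k\in J}F^{kk}b_k^2-N\sum_kF^{kk}\frac{\eta_k^2}{\eta^2}-\frac{NK_0}\eta+2\alpha E+2S .
\]
Fix $N\ge8$ with $16(n-1)\Lambda^2\le N$. For $k\notin J$,
\[
N\frac{\eta_k^2}{\eta^2}\le\frac2N(b_k^2+y_k^2)\le\frac14b_k^2+\alpha\lambda_k^2+\frac1{n-1}.
\]
For $k\in J$,
\[
2b_k^2+N\frac{\eta_k^2}{\eta^2}\le4y_k^2+\frac C{\eta^2}\le\alpha\lambda_k^2+\frac C{\eta^2}.
\]
Therefore
\[
0\ge\alpha E+S-\frac C\eta-\frac C{\eta^2}\sum_{k\in J}F^{kk}.
\]
Since $E\ge\frac1{16}S^2\sum_{k\in J}F^{kk}$, the right side is positive when $\eta S$ is large.
\end{proof}

From now on we write $g=d^{5/4}$.

\begin{theorem}\label{poly}
There is a uniform constant $p\ge1$ such that $S\le Cd^{-p}$ in $U_{2R}$.
\end{theorem}

\begin{proof}
We shall fix a small uniform $\tau>0$, and then a small uniform $d_0>0$. By Theorem \ref{interior},
\begin{equation}\label{top}
S\le C\quad\text{in }U_{3R}\cap\{d\ge d_0\}.
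\end{equation}
So let $x_0\in U_{2R}$ with $\delta:=d(x_0)<d_0$. Put $\ve=\delta/8$ and $A=25K^2$. Let $X$ be the compact set of $(x,h,s)\in\Omega\times\R^n\times\R$ with
\[
\delta/4\le d(x)\le d_0,\qquad|x-x_0|\le R/2,\qquad|h|\le1,\qquad|s|\le1 .
\]
On $X$ we define
\[
k=h-s\beta(x),\qquad\Theta=g(x)-\frac{A|k|^2}{2g(x)},
\]
\[
\eta=u(x+\ve h)-u(x)+\ve\Big(\Theta-s\varphi(x,u(x))-\frac{s^2}2-\tau|x-x_0|^2-\frac{g(x_0)}2\Big).
\]
Below, $d,g,\nu,\beta$ are evaluated at $x$ unless another point is shown.

{\bf Step 1: the support of $\eta$.} Let $x'$ lie on the segment from $x$ to $y:=x+\ve h$. Since $\ve\le d/2$, this segment lies in $U_{3R}$, and \eqref{decay} gives
\begin{equation}\label{s1}
|\beta\cdot Du(x')-\varphi(x,u(x))|\le|w(x')|+C\ve\le Cd^{2/3}.
\end{equation}
Writing $h=k+s\beta$, we obtain
\[
\frac{u(y)-u(x)}\ve-s\varphi\le K|k|+C|s|d^{2/3}\le\frac{A|k|^2}{4g}+\frac{s^2}4+\frac g{25}+Cd^{1/12}g .
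\]
For small $d_0$ it follows that
\[
\frac\eta\ve\le2g-\frac{A|k|^2}{4g}-\frac{s^2}4-\tau|x-x_0|^2-\frac{g(x_0)}2 .
\]
Hence $\eta\le1$. Moreover, for small $d_0$, all the inequalities defining $X$ are strict on $\{\eta>0\}$, except possibly $d\le d_0$.

Take $N,\alpha,\Lambda$ from Lemma \ref{pog}, for a uniform $K_0$ determined in Step 3. Let $(x,h,s)$ be a maximum point over $X$ of
\[
\mathcal G=S(x)\,(\eta^+)^Ne^{\alpha|Du(x)|^2+\Lambda|x|^2}.
\]
Since $\eta(x_0,0,0)=\delta^{9/4}/16$, the maximum is positive. It is enough to show that the maximum is at most $C$, for then $S(x_0)\le C\delta^{-9N/4}$. If $d(x)=d_0$, this follows from \eqref{top}. So we assume that the maximum point is interior to $X$.

{\bf Step 2: variation in $(h,s)$.} The first order conditions are
\[
Du(y)=\frac{Ak}g,\qquad s=\beta\cdot Du(y)-\varphi(x,u(x)).
\]
The vector $k$ is constant in the direction $(\beta,1)$ of the $(h,s)$ space. Using \eqref{s1}, and the second order condition in this direction, we get
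\begin{equation}\label{s2}
|k|\le\frac{Kg}A,\qquad|s|\le Cd^{2/3},\qquad\ve\,D^2u(y)(\beta,\beta)\le1 .
\end{equation}

We claim that, for a small uniform $\tau$,
\begin{equation}\label{W}
W:=D^2u(y)+\ve\,\nu\otimes\nu-3\tau\ve I\in\Gamma_2 .
\end{equation}
Let $F_y$ be the matrix $F$ at $y$, and put $W_0=D^2u(y)+\ve\,\nu\otimes\nu$. Then $W_0\in\Gamma_2$ and
\[
\sigma_2(W_0)=f(y)+\ve F_y[\nu].
\]
By Lemma \ref{alg}(3) and \eqref{s2},
\[
\ve\tr W_0\le3+2|\beta|^4\ve F_y[\nu]\le C_0\,\sigma_2(W_0),
\]
where $C_0$ depends only on $\inf f$ and $\sup|\beta|$. Fix $\tau$ with $3(n-1)C_0\tau<1$. For $0\le t\le3\tau\ve$ we then have
\[
\sigma_2(W_0-tI)\ge\sigma_2(W_0)-(n-1)t\tr W_0>0 .
\]
The trace cannot vanish while $\sigma_2>0$, so \eqref{W} follows.

{\bf Step 3: variation in $x$.} Now freeze $(h,s)$, and regard $\eta$, $\Theta$ and $k$ as functions of $x$. We have
\[
\big|D|k|^2\big|\le C|k||s|,\qquad\big|D^2|k|^2\big|\le C(s^2+|k||s|).
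\]
Together with \eqref{s2} this gives $|D\Theta|\le C$, and so $|D\eta|\le C$. Next,
\begin{align*}
D^2\Theta={}&\Big(1+\frac{A|k|^2}{2g^2}\Big)D^2g-\frac{A|k|^2}{g^3}Dg\otimes Dg\\
&+\frac A{2g^2}\big(Dg\otimes D|k|^2+D|k|^2\otimes Dg\big)-\frac A{2g}D^2|k|^2 .
\end{align*}
We estimate the four terms by \eqref{s2}, which implies $A|k|^2/g^2\le1/25$.
\begin{itemize}
\item The first is at least $\frac5{16}d^{-3/4}\nu\otimes\nu-Cd^{1/4}I$.
\item The second is at least $-\frac1{16}d^{-3/4}\nu\otimes\nu$.
\item The third equals $\nu\otimes v+v\otimes\nu$ with $|v|\le Cd^{-1/3}$. So it is at least $-\frac18d^{-3/4}\nu\otimes\nu-Cd^{1/12}I$.
\item The fourth is at least $-Cd^{1/12}I$.
\end{itemize}
Thus $D^2\Theta\ge\frac18d^{-3/4}\nu\otimes\nu-Cd^{1/12}I$. Also $D^2[\varphi(x,u)]=\varphi_zD^2u+O(1)$. Taking $d_0$ small in terms of $\tau$, we conclude that
\[
D^2\eta\ge W-(1+\ve s\varphi_z)D^2u(x).
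\]
By \eqref{W}, Lemma \ref{alg}(1) and $Lu=2f$, we get $L\eta\ge-C$.

The bounds on $D\eta$ and $L\eta$ do not depend on $\delta,N,\alpha,\Lambda$, and they determine $K_0$. Lemma \ref{pog} now gives $\eta S\le C$ at the maximum point. Hence $\max\mathcal G\le C$.
\end{proof}

\subsection{Tangential derivatives on the boundary}

\begin{lemma}\label{sub}
There are a uniform $d_1>0$ and a function $\Psi$, smooth in $U_{3R}$ and $C^1$ up to $\partial\Omega$, such that
\[
0\le\Psi\le Cd^{5/4},\qquad L\Psi\ge S\qquad\text{in }U_{3R}\cap\{d<d_1\}.
\]
\end{lemma}

\begin{proof}
Let $\epsilon=1/(100K^2)$ and
\[
\Psi_0=w^2+g\,(1+\epsilon|Du|^2).
\]
By \eqref{decay}, $0\le\Psi_0\le Cg$. By \eqref{Lw} and \eqref{decay},
\[
L(w^2)\ge2F[Dw]-Cd^{2/3}(S+\sqrt{SE})\ge2F[Dw]-\epsilon gE-Cd^{1/12}S .
\]
Since $F[D|Du|^2]\le4K^2E$, we also have
\begin{align*}
L\big(g(1+\epsilon|Du|^2)\big)&\ge\tfrac5{16}d^{-3/4}F[\nu]-5\epsilon Kd^{1/4}\sqrt{F[\nu]E}+2\epsilon gE-Cd^{1/4}S\\
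&\ge\tfrac14d^{-3/4}F[\nu]+\epsilon gE-Cd^{1/4}S .
\end{align*}
Adding the two inequalities gives $L\Psi_0\ge\frac14(F[Dw]+F[\nu])-Cd^{1/12}S$.

We claim that $F[Dw]+F[\nu]\ge cS$. By \eqref{Lw} and \eqref{dich}, at least one of the inequalities
\[
S\le C|Dw|,\qquad S\le C,\qquad S\le CF[\nu]
\]
holds. Recall that $F\ge(f/S)I$. In the first case this gives $F[Dw]\ge cS$, and in the other two we get $F[\nu]\ge cS$. So a uniform multiple of $\Psi_0$ has the required properties when $d_1$ is small.
\end{proof}

For $x_0\in\overline\Omega\cap B_{3R/2}$ with $d(x_0)<r^6$, put $V=V(x_0,r)$ and
\[
P=r^{-3}\big(r^{-3}\Psi+d-|x-x_0|^2\big).
\]
Note that $D\Psi=0$ on $\partial\Omega$, and that $r^{-6}\Psi+r^{-3}d\le Cr^{3/2}$ in $V$. So, for small $r_0$ and $r\le r_0$,
\begin{equation}\label{Pprop}
\begin{gathered}
LP\ge r^{-3}S\ \text{ in }V,\qquad D_\beta P\ge\tfrac12r^{-3}\ \text{ on }\overline V\cap\partial\Omega,\\
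P(x_0)\ge0,\qquad P\le r-r^{-3}|x-x_0|^2\ \text{ in }\overline V .
\end{gathered}
\end{equation}

\begin{theorem}\label{bdry}
Let $p_1=6p+1$. For $x_0\in\partial\Omega\cap B_{3R/2}$ and $r\le r_0$,
\[
S(x_0)\le C\sqrt r\,M(x_0,r)+Cr^{-p_1}.
\]
\end{theorem}

\begin{proof}
Write $M=M(x_0,r)$, so that $M\ge c$. For $\xi\in\R^n$ put
\[
t=\xi\cdot\nu(x),\qquad\xi'=\xi-t\beta(x).
\]
Then $\xi'\cdot\nu=0$. Differentiating $w=0$ along $\xi'$ gives
\[
D^2u(\xi',\beta)=\ell\cdot\xi'\quad\text{on }\partial\Omega,\qquad\text{where }\ell_i=\varphi_{x_i}+\varphi_zu_i-u_k\partial_i\beta^k .
\]
We remove this mixed term as in \cite{LTU}, and define
\[
v(x,\xi)=u_{\xi\xi}-2t\,\ell\cdot\xi'-M\big(\textstyle\sup|\beta|^2\,t^2+t^4+|\xi'|^4\big),\qquad\Phi=v+MP .
\]
In $\overline V$ we have $v\le CS|\xi|^2-cM|\xi|^4$. Hence $v\le CS$, and $v<0=v(x,0)$ for $|\xi|\ge C$. So $\Phi$ attains its maximum over $\overline V\times\R^n$ at a point $(x,\xi)$ with $|\xi|\le C$. This maximum is at least $\Phi(x_0,0)\ge0$. We exclude three positions of $x$, taking $r_0$ small.

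{\bf Case 1:} $x\in V$. By \eqref{diff}, \eqref{Lw} and $\sqrt{SE}\le CS^2$, we have $Lv\ge-CMS$. So \eqref{Pprop} gives $L\Phi\ge(r^{-3}-C)MS>0$, which is impossible.

{\bf Case 2:} $|x-x_0|=r$. Then $\Phi\le(C+r-r^{-1})M<0$, which is impossible.

{\bf Case 3:} $x\in\partial\Omega$ and $|x-x_0|<r$. Here
\[
v(x,\xi)-v(x,\xi')=t^2\big(u_{\beta\beta}-M\textstyle\sup|\beta|^2\big)-Mt^4\le-Mt^4 .
\]
By maximality $t=0$, so $\xi$ is tangent to $\partial\Omega$ at $x$. Differentiating $w=0$ twice along the boundary gives $|u_{ijk}\xi^i\xi^j\beta^k|\le CS$. Thus $|D_\beta v|\le CM$, and $D_\beta\Phi\ge(\frac12r^{-3}-C)M>0$. This is impossible because $\beta$ points inward.

Therefore $d(x)=r^6$. By Theorem \ref{poly} and \eqref{Pprop}, $\max\Phi\le Cr^{-6p}+rM$. We evaluate $\Phi$ at $(x_0,r^{1/4}e)$, where $e$ is a unit tangent vector at $x_0$, and obtain
\[
u_{ee}(x_0)\le2\sqrt r\,M+Cr^{-p_1}.
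\]
Now $F[\nu]$ is the tangential trace of $D^2u$. So the theorem follows from \eqref{dich}, \eqref{bb} and the inequality $\sqrt M\le\sqrt r\,M+r^{-1/2}$.
\end{proof}

\section{Proofs of Theorems \ref{thm1}--\ref{thm4}}\label{sec5}

\begin{proof}[Proof of Theorem \ref{thm1}]
We claim that, for $x_0\in\overline{U_R}$ and $r\le r_0$,
\begin{equation}\label{iter}
S(x_0)\le C\sqrt r\,M(x_0,2r)+Cr^{-p_1}.
\end{equation}
If $d(x_0)\ge r^6$, this follows from Theorem \ref{poly}. Otherwise put $M=M(x_0,2r)$, and consider $S+MP$ in $V=V(x_0,r)$. Since $LS\ge-C$, this function is a strict subsolution by \eqref{Pprop}, so it attains its maximum on $\partial V$. It is negative where $|x-x_0|=r$. On $\{d=r^6\}$ and on $\partial\Omega$ it is bounded by the right side of \eqref{iter}, by Theorems \ref{poly} and \ref{bdry} respectively. As $P(x_0)\ge0$, the claim follows.

Let $\rho=R-|x|$, and let $x_0$ be a maximum point of $\rho^{p_1}S$ over $\overline{U_R}$. Take $r=\theta\rho(x_0)$ with $\theta\le\min\{1/4,r_0\}$. Then $M(x_0,2r)\le2^{p_1}S(x_0)$. For a small uniform $\theta$, \eqref{iter} gives
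\[
S(x_0)\le\tfrac12S(x_0)+C\rho(x_0)^{-p_1}.
\]
Hence $|D^2u|\le S\le C$ in $U_{R/2}$.

The same argument applies near every point of $\partial\Omega\cap\overline B_{1/2}$. Theorem \ref{interior} and a finite covering complete the proof.
\end{proof}

By Theorem \ref{thm1}, $D^2u$ stays in a fixed compact subset of $\Gamma_2$. On this set $\sigma_2^{1/2}$ agrees with a concave, uniformly elliptic operator, namely the infimum of its tangent planes at points of the set. Theorem \ref{EK} and the Schauder estimates \cite[Section 6.7]{GT} then give
\begin{equation}\label{higher}
\|u\|_{C^m(U_{1/8})}\le C_m\qquad\text{for every }m .
\end{equation}
Here $C_m$ depends also on higher derivatives of the data.

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $u_0=|x|^2/2$. For $t\in[0,1]$ consider \eqref{GP} with the data
\[
f_t=tf+(1-t)\tbinom n2,\qquad\varphi_t=t\varphi+(1-t)(z-u_0+\beta\cdot Du_0).
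\]
The function $u_0$ is a solution for $t=0$, and $\partial_z\varphi_t\ge\min\{\gamma,1\}$. So the linearized problem is invertible, and the set of $t$ for which a smooth admissible solution exists is open. By Lemma \ref{C0}, \eqref{higher} and the interior estimates, the solutions are bounded in every $C^m(\overline\Omega)$, uniformly in $t$. So this set is also closed. Uniqueness follows from the maximum principle.
\end{proof}

We now recall the definition of a \emph{viscosity solution} of \eqref{P}, with $\varphi=\varphi(x)$. It is a continuous function $u$ on $\overline\Omega\cap B_1$ with the following two properties, for all $C^2$ functions $\phi$ and with touching understood relative to $\overline\Omega$.
\begin{itemize}
\item If $\phi$ touches $u$ from above at $x$, then either $D^2\phi\in\Gamma_2$ and $\sigma_2(D^2\phi)\ge f$ at $x$, or $x\in\partial\Omega$ and $\beta\cdot D\phi\ge\varphi$ at $x$.
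\item If $\phi$ touches $u$ from below at $x$, and $D^2\phi\in\Gamma_2$ and $\sigma_2(D^2\phi)>f$ at $x$, then $x\in\partial\Omega$ and $\beta\cdot D\phi\le\varphi$ at $x$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm2}]
We prove smoothness near a boundary point, which we take to be $0$. We may assume that $\nu(0)=e_n$ and $\beta\cdot\nu=1$. Let $r$ be small, and let $d$ be the signed distance in $B_r$.

{\bf Step 1: a mean convex subdomain.} Choose a smooth convex nondecreasing function $\chi$ that vanishes exactly on $(-\infty,r^2/16]$ and satisfies $\chi(r^2/4)>r$. Put $\rho=\chi(|x|^2)-d$. By Sard's theorem, after multiplying $\chi$ by a constant larger than $1$, zero is a regular value of $\rho$. Let $\Omega'$ be the component of $\{\rho<0\}\cap B_r$ that contains $U_{r/4}$. It is a smooth domain contained in $U_{r/2}$.

Let $\mathbf n=D\rho/|D\rho|$ on $\partial\Omega'$. Then $|\mathbf n+\nu|\le2|D\rho+\nu|\le4r\chi'$. Since $D^2d\,\nu=0$ and $\Delta d\le0$ there,
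\[
\Delta\rho-D^2\rho(\mathbf n,\mathbf n)\ge2(n-1)\chi'-\Delta d+D^2d(\mathbf n+\nu,\mathbf n)\ge(2-Cr)\chi'\ge0 .
\]
So $\partial\Omega'$ has nonnegative mean curvature.

{\bf Step 2: approximation.} Choose a smooth strictly inward field $\tilde\beta$ on $\partial\Omega'$ that equals $\beta$ in $B_{r/5}$. Choose a smooth function $a:\partial\Omega'\to[0,1]$ with $a=0$ in $B_{r/10}$ and $a=1$ outside $B_{r/5}$. Extend $\varphi$ smoothly, and take smooth $g_j$ with $|g_j-u|\le j^{-2}$ on $\overline{\Omega'}$. By Theorem \ref{thm3} there are smooth admissible solutions of
\[
\sigma_2(D^2v_j)=f\ \text{ in }\Omega',\qquad\tilde\beta\cdot Dv_j=\varphi+ja\,(v_j-g_j)+v_j/j\ \text{ on }\partial\Omega'.
\]
Let $\psi=2x_n+|x|^2$, so that $\beta\cdot D\psi\ge1$ on $\partial\Omega\cap B_r$. Put $\ve=(1+\sup_{\Omega'}|u|)/j$ and $\phi=v_j+\ve\psi$. In the rest of this proof $C$ may depend on $u$ and $\Omega'$, but not on $j$.

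Let $x$ be a maximum point of $\phi-u$ over $\overline{\Omega'}$, and suppose that $v_j(x)>u(x)+j^{-2}$. We have $D^2\phi\in\Gamma_2$ and $\sigma_2(D^2\phi)>f$, so $x\in\partial\Omega'$. If $x\in B_{r/5}$, then
\[
\beta\cdot D\phi\ge\varphi+v_j/j+\ve>\varphi\quad\text{at }x,
\]
contrary to the definition of viscosity solution. Hence $a(x)=1$. Since $u$ is Lipschitz, $\tilde\beta\cdot D\phi(x)\le C$, and the boundary condition gives $v_j(x)-g_j(x)\le C/j$.

In every case we conclude that $v_j-u\le C/j$ in $\Omega'$. The same argument at a minimum point of $v_j-\ve\psi-u$ gives $v_j-u\ge-C/j$.

Thus $v_j\to u$ uniformly. In $B_{r/10}$ the boundary condition for $v_j$ reads $\beta\cdot Dv_j=\varphi+v_j/j$, and these data are uniformly smooth. By \eqref{higher}, $u$ is smooth up to the boundary near $0$.

At an interior point we argue in the same way, with $\Omega'$ a small ball and $a\equiv1$. There we use Theorem \ref{interior} and the Evans--Krylov theorem in place of \eqref{higher}.
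\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Since $(\Delta u)^2\ge2$, one of $\pm u$ is admissible, and we may assume it is $u$. Let $l$ be the affine boundary value of $\beta\cdot Du$. For $\rho\ge1$, the functions $u_\rho(x)=\rho^{-2}u(\rho x)$ are uniformly bounded in $B_1^+$. They solve \eqref{P} with $f=1$ and with boundary data $\rho^{-1}l(\rho x)$, which are uniformly bounded in every $C^m$.

By \eqref{higher}, $|D^3u_\rho|\le C$ in $B_{1/8}^+$. This means that $|D^3u|\le C/\rho$ in $B_{\rho/8}^+$. Letting $\rho\to\infty$ gives $D^3u=0$.
\end{proof}

\end{document}
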